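\documentclass[12pt,english]{smfart}

\usepackage{smfthm}
\usepackage{amssymb}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\on}{\operatorname}
\newcommand{\Fr}{\mathrm{Fr}}

\title{Euler systems and Selmer groups of irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonzero Euler system for an absolutely irreducible $p$-adic representation of $G_\QQ$ implies the weak Leopoldt conjecture. If the residual representation is absolutely irreducible, it also gives one divisibility in the main conjecture, including the $\mu$-invariant. No ``large image'' hypothesis is needed. Kolyvagin's derivative classes are replaced by a reciprocity law for triple cup products and a patching argument.
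\end{abstract}

\begin{altabstract}
Nous montrons qu'un syst\`eme d'Euler non nul pour une repr\'esentation absolument irr\'eductible de $G_\QQ$ entra\^{\i}ne la conjecture de Leopoldt faible et, si la repr\'esentation r\'esiduelle est absolument irr\'eductible, une divisibilit\'e dans la conjecture principale. Aucune hypoth\`ese de grande image n'est faite.
\end{altabstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $p$ be an odd prime, $\OO$ the ring of integers of a finite extension of $\Qp$, and $\varpi$ a uniformizer. Throughout, $T$ is an $\OO$-lattice in an \emph{absolutely irreducible} representation $V$ of $G_\QQ$ of dimension $d\geq 2$, unramified outside a finite set of primes $S\ni p$. We show that an Euler system for $T$ bounds the corresponding Selmer group, even when the image of Galois is not large.

The local conjectures $C_{EP}$ and $\delta_{\Zp}$, studied in \cite{Be02} and \cite{BB08}, express the compatibility with the functional equation of the Tamagawa number conjecture \cite{BK90} and of Perrin-Riou's main conjecture \cite{PR95}. Our concern is with these two global conjectures, and we first recall the setting.

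Let $\QQ_\infty$ be the cyclotomic $\Zp$-extension of $\QQ$, with group $\Gamma$, and let $\Lambda=\OO[[\Gamma]]$. Let $\KK$ be the set of finite abelian $p$-extensions of $\QQ$ in which all primes of $S$ split completely. For $K\in\KK$, put $\Lambda_K=\Lambda[\on{Gal}(K/\QQ)]$ and $\TT_K=T\otimes_\OO\Lambda_K$, where $g\in G_\QQ$ acts on $\Lambda_K$ by $[g]^{-1}$. Write $\TT=\TT_\QQ$, and let $S_K$ consist of $S$ and the primes ramified in $K$. We denote by $G_\Sigma$ the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma\cup\{\infty\}$.

Let $d^-$ be the dimension of the $(-1)$-eigenspace of complex conjugation on $V$. Fix a submodule $\LL\subset H^1(\Qp,\TT)$ such that
\[ H^1(\Qp,\TT)/\LL \text{ is torsion-free of rank } d^--1 .\]
If $d^-=1$, then $\LL$ is the whole module. Let $H^1_\LL(K)\subset H^1(G_{S_K},\TT_K)$ consist of the classes whose localization at $p$ lies in $\LL\otimes_\Lambda\Lambda_K$. An \emph{Euler system} is a family of classes $c_K\in H^1_\LL(K)$, for $K\in\KK$, such that
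\[ \on{cor}_{K'/K}(c_{K'})=\prod_{\ell\in S_{K'}\setminus S_K}P_\ell\cdot c_K,
\qquad P_\ell={\det}_{\Lambda_K}(1-\ell^{-1}\Fr_\ell\mid\TT_K), \]
where $\Fr_\ell$ is the arithmetic Frobenius. An Euler system in the sense of \cite{Ru00} or \cite{Ka04} which satisfies the local condition gives such a family.

Finally, let $X$ be the Pontryagin dual of the group of classes in $H^1(\QQ_\infty,\on{Hom}(T,\mu_{p^\infty}))$ which are locally trivial away from $p$ and orthogonal to $\LL$ at $p$. The main conjecture of Kato and Perrin-Riou takes the following form.

\begin{conj}
The $\Lambda$-module $X$ is torsion. If $c_\QQ$ is the suitably normalized zeta element of $T$, then $\on{char}(X)=\on{char}(H^1_\LL(\QQ)/\Lambda c_\QQ)$.
\end{conj}

Kato \cite{Ka99}, Perrin-Riou \cite{PR98} and Rubin \cite{Ru00} used Kolyvagin's method to deduce torsion and one divisibility from the existence of an Euler system. Their theorems, like the refinements in \cite{MR04} and \cite{BSS}, assume:
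\begin{equation}\tag{H}
\text{there is }\sigma\in G_{\QQ(\mu_{p^\infty})}\text{ with }\dim V/(\sigma-1)V=1 .
\end{equation}
To control the power of $p$ they also need $T/(\sigma-1)T$ to be free. Hypothesis (H) can fail for structural reasons. For instance, it fails for every $p$ when $V$ is the tensor product of the representations attached to two modular forms with trivial character (cf.\ \cite{Lo17}). We remove it.

\begin{theo}\label{A}
If there is an Euler system with $c_\QQ\neq0$, then $X$ is torsion and $H^1_\LL(\QQ)$ has rank one. In particular $H^2(G_S,\TT)$ is torsion (the weak Leopoldt conjecture).
\end{theo}

\begin{theo}\label{B}
Suppose moreover that $T/\varpi T$ is absolutely irreducible, or that $\mu(X)=0$. Then
\[ \on{char}(X)\ \text{ divides }\ \on{char}\big(H^1_\LL(\QQ)/\Lambda c_\QQ\big)\ \text{ in }\Lambda . \]
\end{theo}

In \S\ref{appl} we deduce an upper bound of the kind predicted by the Tamagawa number conjecture. We also obtain Kato's divisibility, with the power of $p$, for every newform of weight $\geq 2$ and every odd $p$, and the divisibility for Beilinson--Flach classes in cases where (H) never holds. We do not prove the opposite divisibility, for which see for example \cite{CLW26}.

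Here is the idea of the proof. We use auxiliary primes whose Euler factors are locally \emph{invertible}, unlike Kolyvagin's. The norm relations then say that $c_\QQ$ deforms when $T$ is twisted by characters ramified at these primes. A reciprocity law shows that the primes can be chosen so that the Selmer complex deforms to a \emph{generic} $n\times(n+1)$ matrix. The kernel of such a matrix is generated by its vector of maximal minors, and this gives the bound. The argument works at the prime $\varpi$ of $\Lambda$, and at the other primes after a ramified twist. A congruence then removes the twist.

Several of these ideas have earlier sources. Gras \cite{Gr23} observed that the main conjecture for real abelian fields follows from the capitulation of ideal classes in cyclotomic extensions ramified at inert primes, which he conjectured. Primes with invertible Euler factor are the ``silent'' primes of \cite{MR18}, and they underlie the horizontal Iwasawa algebras of \cite{KN23}. Controlling cup products by Frobenius elements in nilpotent extensions goes back to R\'edei, and is central in Smith's work \cite{Sm22}. The patching is that of \cite{TW95} and \cite{CG18}. Classes built from determinants are the ``basic'' Euler systems of \cite{BS21}. The rigidity of Euler systems is also the subject of the recent preprint \cite{Rig}, in which torsion and $\mu=0$ appear as hypotheses; the second case of Theorem \ref{B} should be compared with it.

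\renewcommand{\thesection}{\Roman{section}}

\section{Selmer complexes}

\Subsection{Reminders and notation}\label{rappels}
Let $\chi$ be the cyclotomic character. We fix a generator $(\zeta_{p^k})_k$ of $\Zp(1)$, and write $G_v$ for a decomposition group at $v$.

Let $\Sigma\supset S$ be finite, and let $R$ be a complete noetherian local ring with finite residue field of characteristic $p$. Let $M$ be a finite free $R$-module with a continuous action of $G_\Sigma$, and put $M'=\on{Hom}_R(M,R)(1)$. The complexes of continuous cochains $C(G_\Sigma,M)$ and $C(G_v,M)$, and
\[ C_c(G_\Sigma,M)=\on{Cone}\Big(C(G_\Sigma,M)\to\bigoplus_{v\in\Sigma}C(G_v,M)\Big)[-1], \]
are perfect and commute with derived base change. Poitou--Tate duality identifies $C(G_\Sigma,M')$ with $\on{RHom}_R(C_c(G_\Sigma,M),R)[-3]$ (see \cite[\S1.6]{FK06} and \cite[Ch.~5]{Ne06}). Tensor products of complexes are always derived. We shall use the following standard facts.

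\begin{enumerate}
\item Let $\lambda\in Z^1(G_\Sigma,M')$, and let $e\in Z^2(G_\Sigma,M)$ vanish on $G_v$ for all $v\in\Sigma$. If $\lambda\cup e=d\epsilon$, then the pairing of $\lambda$ with $(e,0)\in H^2_c(G_\Sigma,M)$ is $\pm\sum_{v\in\Sigma}\on{inv}_v(\epsilon|_{G_v})$. On the image of $H^1(G_v,M)$, the pairing with $\lambda$ is the local Tate pairing.
\item The map $H^2(G_\Sigma,R(1))\to\bigoplus_{v\in\Sigma}R$ given by the local invariants is injective.
\item Let $Q$ be a finite set of primes outside $\Sigma$. The cone of the inflation $C(G_\Sigma,M)\to C(G_{\Sigma\cup Q},M)$ is the sum over $\ell\in Q$ of the complexes $1-\ell^{-1}\Fr_\ell:M\to M$, in degrees $1$ and $2$. Inflation for $M'$ has an adjoint $H^2_c(G_{\Sigma\cup Q},M)\to H^2_c(G_\Sigma,M)$, whose composite with inflation is the map forgetting the supports at $Q$.
\end{enumerate}

If $\pp$ is a prime of $R$, we put $\kappa=\on{Frac}(R/\pp)$, $W=M\otimes\kappa$ and $W'=M'\otimes\kappa$. The cohomology of $W$ means that of $M/\pp M$, tensored with $\kappa$.

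\Subsection{Construction of the complexes}
Put $\LL_p=\LL$, and $\LL_v=H^1(G_v,\TT)$ for $v\in S\setminus\{p\}$. No prime splits completely in $\QQ_\infty$, so $H^0(G_v,\TT)=0$ and $H^2(G_v,\TT)$ is torsion. Choose a finite free resolution $U_v$ of $\LL_v[-1]$ and a map $U_v\to C(G_v,\TT)$ inducing the inclusion of $\LL_v$. Its cone $U'_v$ has cohomology $H^1(G_v,\TT)/\LL_v$ and $H^2(G_v,\TT)$, in degrees $1$ and $2$.

For $K\in\KK$ and $v\in S$, we have $C(G_v,\TT_K)=C(G_v,\TT)\otimes_\Lambda\Lambda_K$. We can therefore define
\[ D_K=\on{Cone}\Big(C(G_{S_K},\TT_K)\oplus\bigoplus_{v\in S}U_v\otimes\Lambda_K\to\bigoplus_{v\in S}C(G_v,\TT_K)\Big)[-1]. \]
This is a perfect complex over the local ring $\Lambda_K$. For $K\subset K'$ there are exact triangles
\begin{gather}
D_K\to C(G_{S_K},\TT_K)\to\bigoplus_{v\in S}U'_v\otimes\Lambda_K, \label{t1}\\
C_c(G_{S_K},\TT_K)\to D_K\to\bigoplus_{v\in S}U_v\otimes\Lambda_K\oplus\bigoplus_{\ell\in S_K\setminus S}C(G_\ell,\TT_K), \label{t2}\\
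D_K\xrightarrow{\ \iota\ }D_{K'}\otimes_{\Lambda_{K'}}\Lambda_K\to\bigoplus_{\ell\in S_{K'}\setminus S_K}\big[\TT_K\xrightarrow{1-\ell^{-1}\Fr_\ell}\TT_K\big]. \label{t3}
\end{gather}
Hence $H^1(D_K)=H^1_\LL(K)$, and $H^2(D_\QQ)=X$ by duality. Multiplication by $P=\prod P_\ell$ is homotopic to zero on the last term of (\ref{t3}). The norm relation says that $c_{K'}$ maps to $P\,\iota(c_K)$.

\begin{lemm}\label{ampl}
Let $\pp$ be a prime of $\Lambda_K$ of height $\leq1$, and let $W=\TT_K\otimes\kappa$.
\begin{enumerate}
\item The cohomology of $D_K\otimes\kappa$ lies in degrees $1$ and $2$, with dimensions $n+1$ and $n$ for some $n\geq 0$. The space $\mathcal H=H^1(D_K\otimes\kappa)$ injects into $H^1(G_{S_K},W)$.
\item Suppose that $H^2(G_\ell,W)=0$ for $\ell\in S_K\setminus S$. Then $\mathcal H'=H^2(D_K\otimes\kappa)^*$ injects into $H^1(G_{S_K},W')$. Moreover $\on{inv}_v(\lambda\cup\xi)=0$ for all $\lambda\in\mathcal H'$, $\xi\in\mathcal H$ and $v\in S_K$.
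\end{enumerate}
\end{lemm}

\begin{proof}
Neither $W$ nor $W'$ has nonzero invariants. Indeed, if $p\notin\pp$ they are irreducible of dimension $\geq 2$. If $p\in\pp$, an open subgroup acts on them by a character of infinite order.

The localization of $\Lambda$ at $\pp\cap\Lambda$ is a field or a discrete valuation ring, over which $H^1(U'_v)$ becomes free. So $U'_v\otimes\kappa$ has cohomology in degrees $1$ and $2$. Now (\ref{t1}) gives the vanishing in degrees $\leq0$ and the injectivity, and (\ref{t2}) gives the vanishing in degrees $\geq3$. The difference of the dimensions is $d^--(d^--1)=1$, by the Euler characteristic formula.

Under the hypothesis of (2), triangle (\ref{t2}) presents $H^2(D_K\otimes\kappa)$ as the quotient of $H^2_c(G_{S_K},W)$ by the images of the $H^1(U_v\otimes\kappa)$ and the $H^1(G_\ell,W)$. Each local component of $\xi$ comes from the corresponding group, so it is orthogonal to $\lambda$.
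\end{proof}

\Subsection{Basic classes}
If $\Phi$ is an $n\times(n+1)$ matrix, let $m(\Phi)\in\ker\Phi$ be the vector of its signed maximal minors (it is $1$ if $n=0$).

Represent $D_K$ by a bounded complex $F$ of finite free modules. By Lemma \ref{ampl}, the modules $\mathcal F^1=\on{coker}(F^0\to F^1)$ and $\mathcal F^2=\ker(F^2\to F^3)$ define vector bundles on the punctured spectrum of $\Lambda_K$, whose ranks differ by one. The rest of $F$ resolves them by free modules, so their determinants are trivial. After choosing trivializations, the maximal minors of $\mathcal F^1\to\mathcal F^2$ give a section
\[ \delta_K\ \text{ of }\ H^1(D_K)\ \text{ over the whole punctured spectrum.} \]
If $\Phi:\Lambda_{K,\pp}^{n+1}\to\Lambda_{K,\pp}^n$ is a minimal model of $D_{K,\pp}$, then $\delta_K$ is a unit multiple of $m(\Phi)$ at $\pp$.

\begin{defi}
The class $c_K$ is \emph{basic at $\pp$} if $c_K\in\Lambda_{K,\pp}\cdot\delta_K$.
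\end{defi}

We shall recognize basic classes by the following form of the Hilbert--Burch theorem.

\begin{lemm}\label{hb}
Let $A$ be an artinian local ring with $\mm_A^s=0$. Let $\Phi(x)$ be an $n\times(n+1)$ matrix over $\mathcal A=A[x_1,\dots,x_r]/(x_1,\dots,x_r)^{2s}$, where $r=n(n+1)$. Suppose that modulo $\mm_A$ we have $\Phi(0)=0$, and the matrices $\partial\Phi/\partial x_i(0)$ form a basis of the space of matrices. If $\Phi(x)w(x)=0$, then $w(0)\in A\cdot m(\Phi(0))$.
\end{lemm}

\begin{proof}
We may assume that $n\geq1$. Let $Y$ be a matrix of indeterminates, and write $m(Y)=(m_i)$. The minors $m_1$ and $m_2$ are coprime over the residue field, so they form a regular sequence in $A[Y]$. If $Yu=0$, Cramer's rule gives $m_iu_j=m_ju_i$. Hence $m_1$ divides $u_1$, and $u\in A[Y]\,m(Y)$.

The substitution $Y\mapsto\Phi(x)$ identifies $\mathcal A$ with $A[Y]/(Y-\Phi(0))^{2s}$, and $(Y-\Phi(0))^{2s}\subset(Y)^{s+1}$. Lift $w$ to a vector of polynomials in $Y$. Its homogeneous components of degree $<s$ are killed by $Y$, so they are multiples of $m(Y)$. The other components vanish at $Y=\Phi(0)$.
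\end{proof}

\section{Deformations of Selmer complexes}

In this section we fix $K\in\KK$, and write $R=\Lambda_K$, $M=\TT_K$, $\Sigma=S_K$ and $D=D_K$. Let $\mm$ be the maximal ideal of $R$ and $I\subset\mm$ an ideal. Put $\bar R=R/I$, $\bar M=M/IM$ and $\bar M'=M'/IM'$. Let $N\subset G_\Sigma$ be the subgroup which acts trivially on $\bar M$ and on $\mu_{p^\infty}$.

\Subsection{Commutators}
Cocycles $\xi\in Z^1(G_\Sigma,\bar M)$ and $\lambda\in Z^1(G_\Sigma,\bar M')$ restrict to equivariant homomorphisms on $N$, which depend only on their classes. For $g,h\in N$, put
\[ [\lambda,\xi](g,h)=\langle\lambda(h),\xi(g)\rangle-\langle\lambda(g),\xi(h)\rangle\in\bar R(1)=\bar R. \]
If $z$ is given as a product of commutators $ghg^{-1}h^{-1}$ of elements of $N$, let $[\lambda,\xi]_z$ be the sum of the corresponding values. Note that $\xi(z)=0$ and $\lambda(z)=0$.

Suppose that $\lambda\cup\xi=db$. Then $b(gg')=b(g)+b(g')-\langle\lambda(g),\xi(g')\rangle$ for $g\in N$ and $g'\in G_\Sigma$. Comparing $b(gh)$ with $b(hg)$, we find that
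\begin{equation}\label{comm}
b(z\tau)-b(\tau)=[\lambda,\xi]_z\qquad\text{for all }\tau\in G_\Sigma .
\end{equation}

\begin{lemm}\label{span}
Let $I=\pp$ be prime. Suppose that $W$ is absolutely irreducible, that $W\not\simeq W'$, and that restriction to $N$ is injective on $H^1(G_\Sigma,W)$ and on $H^1(G_\Sigma,W')$. Then the forms $[\cdot,\cdot](g,h)$ span the space of all bilinear forms on $H^1(G_\Sigma,W')\times H^1(G_\Sigma,W)$.
\end{lemm}

\begin{proof}
Choose bases $\xi_1,\dots,\xi_a$ and $\lambda_1,\dots,\lambda_{a'}$. The $\kappa$-span of the vectors $((\xi_i(g))_i,(\lambda_j(g))_j)$, for $g\in N$, is a subrepresentation of $W^a\oplus W'^{\,a'}$. If it were proper, Schur's lemma would give a linear relation among the $\xi_i|_N$ or among the $\lambda_j|_N$. So it is everything. By bilinearity, the span of our forms contains the matrix $(\langle w'_j,w_i\rangle)_{i,j}$ for all choices of $w_i\in W$ and $w'_j\in W'$. These matrices include the elementary ones.
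\end{proof}

We say that $\tau\in G_\Sigma$ is \emph{scalar, of ratio $\alpha$,} if $\chi(\tau)-1\in I$ and $\tau$ acts on $\bar M$ by $\alpha\in\bar R^\times$. It then acts on $\bar M'$ by $\alpha^{-1}$. For any cocycle $\xi$, the class of $(\alpha-1)\xi$ contains the cocycle
\[ g\mapsto(\alpha-1)\xi(g)-(g-1)\xi(\tau), \]
which vanishes at $\tau$. Since $\tau$ is central modulo $N$, this cocycle is zero if $\xi|_N=0$. The same applies to $\bar M'$. In particular, the injectivity required in Lemma \ref{span} holds as soon as there is a scalar element of ratio $\alpha\neq1$.

\Subsection{A reciprocity law}
Let $\psi:G_\QQ\to\ZZ/q\ZZ$ be a surjective character, with $q$ a power of $p$, which is trivial on $G_v$ for all $v\in\Sigma$. It cuts out a field $L$ with $KL\in\KK$ and $\Lambda_{KL}=R[x]/((1+x)^q-1)$. Let $B$ be a quotient of $R$ killed by $q$. The complex $D_{KL}\otimes B[x]/(x^2)$ gives a Bockstein map
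\[ \beta_\psi:H^1(D_{KL}\otimes B)\to H^2(D_{KL}\otimes B). \]

Fix a scalar element $\tau$ of ratio $\alpha$, and a product $z$ of commutators of elements of $N$. Fix also finitely many classes $\tilde\xi\in H^1(D\otimes\bar R)$, with images in $H^1(G_\Sigma,\bar M)$ represented by cocycles $\xi$, and finitely many cocycles $\lambda\in Z^1(G_\Sigma,\bar M')$. Assume that they all satisfy
\[ \xi(\tau)=0,\qquad\lambda(\tau)=0,\qquad\on{inv}_v(\lambda\cup\xi)=0\quad(v\in\Sigma). \]

\begin{prop}\label{rec}
Let $j\geq1$ and $B=R/(I+\mm^j)$, and let $q$ be the largest power of $p$ dividing both $p^j$ and $\chi(\tau)-1$. There are arbitrarily large primes $\ell\neq\ell'$ and a character $\psi$ as above, of conductor $\ell\ell'$ and totally ramified at both primes, with the following properties.
\begin{enumerate}
\item $P_\ell P_{\ell'}=(1-\alpha)^{2d}$ in $B$.
\item For each $\tilde\xi$, the class $\beta_\psi(\iota\tilde\xi)$ is the image of a class $\eta\in H^2_c(G_\Sigma,M\otimes B)$ such that $\langle\lambda,\eta\rangle=\pm[\lambda,\xi]_z$ in $B$ for each $\lambda$. The sign is universal.
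\end{enumerate}
\end{prop}

\begin{proof}
The ring $B$ is finite and killed by $q$. By \S\ref{rappels}~(2), we can write $\lambda\cup\xi=db$ for each pair $(\lambda,\xi)$. Take a finite quotient of $G_\Sigma$ which acts on $M\otimes B$, on $\mu_q$ and on the $q$-th roots of the primes of $\Sigma$, and through which all the $\xi$, $\lambda$ and $b$ factor after reduction to $B$. By Chebotarev's theorem, there are primes $\ell$ and $\ell'$, and places above them, whose Frobenius elements in this quotient are $\tau$ and $z\tau$. Both primes are $\equiv1\bmod q$, and (1) holds.

Define a Dirichlet character $\psi_\ell:(\ZZ/\ell\ZZ)^\times\to\ZZ/q\ZZ$ by the congruence $u^{(\ell-1)/q}\equiv\zeta_q^{\psi_\ell(u)}$ at the chosen place. Define $\psi_{\ell'}$ likewise, and put $\psi=\psi_{\ell'}-\psi_\ell$. For $v\in\Sigma$, the value $\psi_\ell(v)$ gives the action of $\Fr_\ell$ on $v^{1/q}$. As $z$ is a product of commutators of elements fixing $\mu_q$, it fixes all $q$-th roots of $v$. So $\psi_\ell(v)=\psi_{\ell'}(v)$, and $\psi$ is trivial on $G_v$.

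Over $B[x]/(x^2)$, the differential of global cochains becomes $d-x\,\psi\cup(\cdot)$, while the local terms of the cone do not depend on $x$. Hence $\beta_\psi(\iota\tilde\xi)$ is represented by $(-\psi\cup\xi,0,0)$. The pointwise product $\psi\xi$ vanishes on $G_v$ for $v\in\Sigma$, and $d(\psi\xi)=-\psi\cup\xi-\xi\cup\psi$. So $\beta_\psi(\iota\tilde\xi)$ is also represented by $(\xi\cup\psi,0,0)$.

Over $B$, the cocycles $\xi$ and $\lambda$ vanish on $G_\ell$ and $G_{\ell'}$, because they are unramified there and vanish at $\tau$ and at $z\tau$. Thus $\xi\cup\psi$ vanishes on the decomposition groups of all primes of $\Sigma\cup\{\ell,\ell'\}$, and defines a class with compact support. Let $\eta$ be its image in $H^2_c(G_\Sigma,M\otimes B)$. By \S\ref{rappels}~(3), $\eta$ maps to $\beta_\psi(\iota\tilde\xi)$. Since $\lambda\cup\xi\cup\psi=d(b\cup\psi)$, \S\ref{rappels}~(1) gives
\[ \pm\langle\lambda,\eta\rangle=\on{inv}_\ell(b\cup\psi)+\on{inv}_{\ell'}(b\cup\psi). \]

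On $G_\ell$, the cochain $b$ is an unramified cocycle with values in $B(1)$. It is therefore a $B$-multiple of the Kummer cocycle of a unit $u$, whose value at $\Fr_\ell$ is $\zeta_q^{\psi_\ell(u)}$. Local class field theory gives $\on{inv}_\ell(u\cup\psi_\ell)=\pm\psi_\ell(u)$ and $\on{inv}_\ell(u\cup\psi_{\ell'})=0$. The same holds at $\ell'$, with the same sign. Hence $\langle\lambda,\eta\rangle=\pm(b(z\tau)-b(\tau))$, and we conclude by (\ref{comm}).
\end{proof}

\Subsection{Patching}
From now on, $(c_K)$ is an Euler system. Let $I=\pp$ be a prime of height one such that $H^2(G_\ell,W)=0$ for $\ell\in\Sigma\setminus S$. Let $\tau$ be scalar of ratio $\alpha\neq1$, and let $z_1,\dots,z_r$ be products of commutators of elements of $N$. Put
\[ R_\infty=R[[x_1,\dots,x_r]]\big/\big((1+x_i)^{\chi(\tau)-1}-1\big)_{1\leq i\leq r}, \]
so that $R_\infty/(x)=R$ and $R_\infty/(\pp,(x)^2)=\bar R[x]/(x)^2$.

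\begin{prop}\label{patch}
There are a bounded complex $F_\infty$ of finite free $R_\infty$-modules, a class $c_\infty\in H^1(F_\infty)$ and a quasi-isomorphism $D_\pp\simeq F_\infty\otimes R_\pp$ with the following properties.
\begin{enumerate}
\item The class $c_\infty$ specializes to a unit multiple of $c_K$ in $H^1(D_\pp)$.
\item The Bockstein map $\beta_i:\mathcal H\to(\mathcal H')^*$ of $F_\infty$ in the direction $x_i$ is given by the form $\pm[\cdot,\cdot]_{z_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
After scaling, bases of $\mathcal H$ and $\mathcal H'$ are given by classes $\tilde\xi$ and cocycles $\lambda$ over $\bar R$ with $\xi(\tau)=0$ and $\lambda(\tau)=0$. The local invariants of $\lambda\cup\xi$ vanish, by Lemma \ref{ampl} and because $\bar R$ is a domain.

For each $j$, apply Proposition \ref{rec} to $z_1,\dots,z_r$, with $2r$ distinct primes. Write $B_j$ and $q_j$ for $B$ and $q$. The $r$ characters cut out a field $L_j$ with group $(\ZZ/q_j\ZZ)^r$, and $\Lambda_{KL_j}$ is a quotient of $R_\infty$. Let $F_j$ be a minimal free model of $D_{KL_j}$. By (\ref{t3}), the degrees and ranks of its terms are bounded independently of $j$, and we may assume that they are constant. Let $\Pi_j\in R$ be the product of the $2r$ Euler factors.

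Fix finite free models $E\to F$ of $C_c(G_\Sigma,M)\to D$, and cocycles in $F$ and $F\otimes\bar R$ representing $c_K$ and the $\tilde\xi$. For each $j$ we record:
\begin{itemize}
\item the differential of $F_j$, and a cocycle representing $c_{KL_j}$;
\item a chain map $\iota_j:F\to F_j/(x)$ representing $\iota$, and a null-homotopy of multiplication by $\Pi_j$ on its cone;
\item an element of $F_j^0/(x)$ whose differential is $c_{KL_j}-\Pi_j\iota_j(c_K)$;
\item for each $i$ and $\tilde\xi$, a cocycle of $E\otimes B_j$ representing the class $\eta$ of Proposition \ref{rec}, and an element of $F_j^1\otimes B_j$ whose differential is the difference between $\beta_i(\iota_j\tilde\xi)$ and the image of that cocycle.
\end{itemize}
These are finitely many matrices of fixed sizes over quotients of the compact ring $R_\infty$. Lift them to $R_\infty$ and pass to a subsequence along which they converge. The kernels of $R_\infty\to\Lambda_{KL_j}$ and of $\bar R\to B_j$ tend to zero, so the identities satisfied by these matrices hold in the limit over $R_\infty$, $R$ or $\bar R$ respectively.

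We obtain $F_\infty$, $c_\infty$ and $\iota_\infty:F\to F_\infty/(x)$. The limit $\Pi$ of the $\Pi_j$ is congruent to $(1-\alpha)^{2dr}$ modulo $\pp$, so it is a unit of $R_\pp$. Hence $\iota_\infty$ is a quasi-isomorphism at $\pp$, and (1) follows. The limits of the classes $\eta$ lie in $H^2_c(G_\Sigma,\bar M)$ and pair with $\lambda$ to $\pm[\lambda,\xi]_{z_i}$ in $\bar R$. This gives (2).
\end{proof}

The ring $\Lambda_K$ has a single prime $\pp_0$ of height one containing $p$. Its localization is $\Lambda_{(\varpi)}[\on{Gal}(K/\QQ)]$, and $\Lambda_K/\pp_0=\Lambda/\varpi$.

\begin{prop}\label{basic}
Let $\pp$ be a prime of height one of $\Lambda_K$. The class $c_K$ is basic at $\pp$ in each of the following cases:
\begin{enumerate}
\item $\pp=\pp_0$ and $T/\varpi T$ is absolutely irreducible;
\item $p\notin\pp$, $K\neq\QQ$, and the character $\on{Gal}(K/\QQ)\to\kappa^\times$ is ramified at every prime of $S_K\setminus S$.
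\end{enumerate}
\end{prop}

\begin{proof}
In case (1), let $\tau$ act trivially on $T/\varpi T$, with $\chi(\tau)\neq1$ and $\chi(\tau)$ as close to $1$ as we wish. Its ratio $[\tau]^{-1}$ is transcendental over $\mathbf F_p$. Such elements exist in every $G_\ell$.

In case (2), let $\tau$ be an element of inertia at a prime $\ell\in S_K\setminus S$ on which the character is nontrivial. Then $\chi(\tau)=1$, and $\tau$ is scalar, its ratio being a nontrivial root of unity of odd order.

In both cases $W$ is absolutely irreducible, and $W\not\simeq W'$ because $\alpha\neq\alpha^{-1}$. Also $H^2(G_\ell,W)=H^0(G_\ell,W')^*=0$ for $\ell\in S_K\setminus S$. By Lemmas \ref{ampl} and \ref{span}, we can choose $r=n(n+1)$ commutators $z_i$ such that the $[\cdot,\cdot]_{z_i}$ form a basis of the bilinear forms on $\mathcal H'\times\mathcal H$.

Let $s\geq1$, $A=R_\pp/\pp^sR_\pp$ and $\mathcal A=A[x]/(x)^{2s}$. In case (2), $\mathcal A$ is an $R_\infty$-algebra. In case (1) this is true once $\chi(\tau)$ is close enough to $1$, since $p$ and the $x_i$ are nilpotent in $\mathcal A$. By Proposition \ref{patch}, a minimal model of $F_\infty\otimes\mathcal A$ is a matrix $\Phi(x)$ as in Lemma \ref{hb}: its linear terms modulo $\pp$ are the $\beta_i$. The matrix $\Phi(0)$ is a minimal model of $D\otimes A$, and $c_\infty$ gives a vector $w(x)\in\ker\Phi(x)$ such that $w(0)$ is a unit multiple of $c_K$.

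Lemma \ref{hb} shows that $c_K\in R_\pp\delta_K+\pp^sR_\pp^{n+1}$, in a minimal model of $D_\pp$. This holds for all $s$, and Krull's intersection theorem finishes the proof.
\end{proof}

\section{Bounds for Selmer groups}

\Subsection{The weak Leopoldt conjecture}

\begin{proof}[Proof of Theorem \ref{A}]
We take $K=\QQ$ and write $c=c_\QQ$. Since $V$ has no invariants under $G_{\QQ_\infty}$, the module $H^1(G_S,\TT)$ is torsion-free, so $c$ is not torsion. Suppose that $X$ is not torsion. By duality, there is a non-torsion class $\lambda\in H^1(G_S,\TT')$ which is orthogonal to every $\LL_v$.

Let $N_0\subset G_S$ be the subgroup acting trivially on $T$ and on $\mu_{p^\infty}$, and let $g,h\in N_0$. We claim that $[\lambda,c](g,h)=0$.

Take $I=p^k\Lambda$, and let $\tau$ act trivially on $T/p^kT$ and on $\mu_{p^k}$, with $\chi(\tau)\neq1$. It is scalar of ratio $\alpha=[\tau]^{-1}$, and $\alpha-1$ is not a zero divisor in $\Lambda/p^k$. Apply Proposition \ref{rec} to the classes $(\alpha-1)c$ and $(\alpha-1)\lambda$ and to the commutator of $g$ and $h$. Put $P=P_\ell P_{\ell'}$.

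The class $P\iota(c)$ lifts to $c_L$, so it is killed by $\beta_\psi$. Hence $P\eta$ maps to zero in $H^2(D_L\otimes B)$. By (\ref{t3}), $P^2\eta$ maps to zero in $H^2(D_\QQ\otimes B)$. By (\ref{t2}) it comes from $\bigoplus_v\LL_v\otimes B$, and is therefore orthogonal to $\lambda$. Thus
\[ (\alpha-1)^{4d+2}\,[\lambda,c](g,h)=0\quad\text{in }\Lambda/(p^k,\mm^j). \]
Letting $j\to\infty$ gives $[\lambda,c](g,h)\in p^k\Lambda$. As $k$ is arbitrary, the claim follows.

The claim contradicts Lemma \ref{span} for $\pp=0$, whose hypotheses we now check. The representation $W$ is a twist of $V$, and $\det W\neq\det W'$. The group $G_S/N_0$ is a compact $p$-adic Lie group, so its open subgroups have a bounded number of topological generators. By Shapiro's lemma, $H^1(G_S/N_0,\TT)$ and $H^1(G_S/N_0,\TT')$ are then finitely generated over $\OO$, hence torsion over $\Lambda$. So restriction to $N_0$ is injective on the cohomology of $W$ and $W'$.

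Therefore $X$ is torsion, and $H^1_\LL(\QQ)$ has rank one by Lemma \ref{ampl}. Finally, (\ref{t1}) shows that $H^2(G_S,\TT)$ is torsion.
\end{proof}

\Subsection{The main conjecture}
We now assume the hypotheses of Theorem \ref{B}. Fix $a\geq 0$ such that $|\zeta-1|>|\varpi|$ for every root of unity $\zeta$ of $p$-power order $>p^a$. If $\rho$ is a character of $\on{Gal}(K/\QQ)$, we write $\delta_K(\rho)$ for the value of $\delta_K$ at the corresponding generic point of $\on{Spec}\Lambda_K$.

\begin{lemm}\label{field}
There are cyclic fields $K\in\KK$ of arbitrarily large degree, totally ramified at each ramified prime, such that $c_K$ is basic at $\pp_0$ and $\delta_K(\rho)\neq0$ for all $\rho$ of order $>p^a$.
\end{lemm}

\begin{proof}
We work over the base field $\QQ$, with $I=\pp_0=\varpi\Lambda$. Let $n=\dim H^2(D_\QQ\otimes\kappa)$, and take $\tau$ as in case (1) of Proposition \ref{basic}, with $\chi(\tau)-1$ of large valuation $k$. All Euler factors are nonzero modulo $\varpi$. So by (\ref{t3}), for every $K\in\KK$ the minimal model of $D_K$ at $\pp_0$ is an $n\times(n+1)$ matrix.

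If $\mu(X)=0$, then $n=0$ and $\delta_K$ generates the free module $H^1(D_K)_{\pp_0}$. Any field given by Proposition \ref{rec}, with $z=1$ and $j\geq k$, will do.

Suppose now that $T/\varpi T$ is absolutely irreducible. Every $c_K$ is basic at $\pp_0$ by Proposition \ref{basic}. The forms $[\cdot,\cdot]_z$ on $\mathcal H'\times\mathcal H$ make up an additive group, which spans the space of all forms. This group is stable under multiplication by $\alpha+\alpha^{-1}$, because
\[ [\lambda,\xi](\tau g\tau^{-1},h)+[\lambda,\xi](\tau^{-1}g\tau,h)=(\alpha+\alpha^{-1})\,[\lambda,\xi](g,h). \]
As $\mathbf F_p[\alpha+\alpha^{-1}]$ is infinite, the group is Zariski dense. So some $[\cdot,\cdot]_z$ has rank $n$.

Apply Proposition \ref{patch} with $r=1$ to this $z$. Then $H^2(F_\infty\otimes\kappa[x]/(x^2))$ has dimension $n$ over $\kappa$. A minor over $\Lambda/\varpi$ which is nonzero in the limit is nonzero for large $j$ in the subsequence. Hence $H^2(F_j\otimes\kappa[x]/(x^2))$ has dimension $\leq n$ for such $j$.

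Take $K=L_j$, which is cyclic of degree $p^k$. Its minimal model at $\pp_0$ satisfies $\Phi\equiv x\Phi_1$ modulo $(\varpi,x^2)$, and the dimension above is $2n-\on{rank}\Phi_1$. So $\Phi_1$ has rank $n$. A character $\rho$ of order $>p^a$ sends $x$ to $\zeta-1$ with $|\zeta-1|>|\varpi|$. The matrix $\rho(\Phi)/(\zeta-1)$ then reduces to $\Phi_1$, and so it has a nonzero maximal minor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, there is $f_0\in\on{Frac}(\Lambda)^\times$ such that $\on{char}(H^1_\LL(\QQ)/\Lambda c_\QQ)=f_0\on{char}(X)$. We must show that $f_0\in\Lambda$. Let $K$ be as in Lemma \ref{field}, with group $\Delta=\langle\sigma\rangle$ of order $p^k$. Write
\[ c_K=f\,\delta_K\qquad\text{with }f\in\Lambda_{(\varpi)}[\Delta]. \]

Let $\rho$ be a character of order $>p^a$, and let $\OO_\rho$ be the ring of integers of the field generated over $\OO$ by its values. The element $f(\rho)$ is integral at the prime of height one of $\OO_\rho[[\Gamma]]$ which contains $p$. At any other prime of height one, $c_K(\rho)$ is an integral multiple of $\delta_K(\rho)$, by Proposition \ref{basic}~(2). Since $\delta_K(\rho)\neq0$, the multiplier is $f(\rho)$. Hence
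\[ f(\rho)\in\OO_\rho[[\Gamma]]. \]

At the trivial character we have $P\,c_\QQ=f(1)\,\delta_K(1)$, where $P=\prod_{\ell\in S_K\setminus S}P_\ell$. Let $\qq$ be a prime of height one of $\Lambda$. By (\ref{t3}), the complex $D_K\otimes\Lambda_\qq$ has $H^1$ equal to $H^1_\LL(\QQ)_\qq$, and its $H^2$ has length $\on{length}(X_\qq)+v_\qq(P)$. Over a discrete valuation ring, the length of the cokernel of $\Phi$ is the length of $\ker\Phi$ modulo $m(\Phi)$. So $v_\qq(f(1))=v_\qq(f_0)$ for all $\qq$, that is, $f(1)\in\Lambda^\times f_0$.

Now put $f'=(1+\sigma+\dots+\sigma^{p^a-1})f$. Then $f'(1)=p^af(1)$, and $f'(\rho)=0$ if $\rho\neq1$ has order $\leq p^a$. The sum $\sum_{\rho\neq1}f'(\rho)$ is thus integral and Galois invariant, so it lies in $\Lambda$. By orthogonality of characters, $\sum_\rho f'(\rho)\in p^k\Lambda_{(\varpi)}$. Therefore
\[ p^af_0\in\Lambda+p^k\Lambda_{(\varpi)} \]
for arbitrarily large $k$.

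We know that $f_0\in\Lambda_{(\varpi)}$, so we can write $f_0=u/w$ with $u,w\in\Lambda$ and $\varpi\nmid w$. Then $p^au\in\bigcap_k(w\Lambda+p^k\Lambda)=w\Lambda$. Since $w$ is prime to $\varpi$, it divides $u$.
\end{proof}

\Subsection{Applications}\label{appl}
We first descend to $\QQ$. Let $e$ generate the characteristic ideal of $\bigoplus_{v\in S}H^2(G_v,\TT)$; away from $p$ it is the product of the Euler factors. Let $c^S\in H^1(G_S,T)$ be the image of $e\,c_\QQ$.

\begin{coro}
Suppose that $d^-=1$ and that $T/\varpi T$ is absolutely irreducible. If $c^S\neq0$, then $H^1(G_S,T)$ has rank one, $H^2(G_S,T)$ is finite, and
\[ \#H^2(G_S,T)\ \text{ divides }\ [H^1(G_S,T):\OO\,c^S]. \]
\end{coro}

\begin{proof}
As $T/\varpi T$ has no invariants, $C(G_S,\TT)$ is represented by a matrix $\Phi:\Lambda^{n+1}\to\Lambda^n$. By (\ref{t1}) and Lemma \ref{ampl}, its cokernel has characteristic ideal $e\on{char}(X)$. Theorem \ref{B} then gives $e\,c_\QQ\in\Lambda\,m(\Phi)$. It remains to specialize along $\Lambda\to\OO$.
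\end{proof}

Next, let $f$ be a newform of weight $\geq2$, and let $T$ be a twist of Kato's lattice $V_{\OO}(f)$ by a power of the Teichm\"uller character. Let $Z\subset H^1(G_S,\TT)$ be the module generated by the integral zeta elements of \cite[Th.~12.6]{Ka04}. It is nonzero, and has finite index in Kato's module $Z(f,T)$. Each of its generators is the class $c_\QQ$ of an Euler system, for a suitable $S$ \cite[Ex.~13.3]{Ka04}.

\begin{coro}
For every newform $f$ of weight $\geq 2$ and every odd prime $p$, the ideal $\on{char}(X)$ divides $\on{char}(H^1(G_S,\TT)/Z)$ in $\Lambda$.
\end{coro}

\begin{proof}
The representation $V$ is absolutely irreducible, with $d^-=1$. Neither $X$ nor $H^1(G_S,\TT)$ depends on $S$. If $T/\varpi T$ is not absolutely irreducible, its constituents are Dirichlet characters. Then $\mu(X)=0$ by the theorem of Ferrero and Washington (cf.\ \cite[\S3]{CS05}). So Theorem \ref{B} applies to each nonzero generator of $Z$, and at any prime of height one, $Z$ is generated by one of them.
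\end{proof}

Kato proved this divisibility up to a power of $p$, and integrally when the image of $G_{\QQ(\mu_{p^\infty})}$ contains $\on{SL}_2(\Zp)$ \cite[Th.~12.5]{Ka04}.

Finally, let $p\geq5$, and let $f$ and $g$ be $p$-ordinary newforms of weights $\geq2$ and levels prime to $p$. Let $T$ be a Teichm\"uller twist of the lattice $M(f)^*\otimes M(g)^*$ of \cite{KLZ17}, and let $T^{--}$ be its quotient of rank one given by the two ordinary filtrations at $p$. Here $d^-=2$, and we take
\[ \LL=\ker\big(H^1(\Qp,\TT)\to H^1(\Qp,\TT^{--})/\text{torsion}\big). \]
The Beilinson--Flach classes give an Euler system with this local condition \cite[\S8 and \S11]{KLZ17}. Write $\mathcal{BF}$ for its class over $\QQ$. Theorems \ref{A} and \ref{B} give:

\begin{coro}
If $V$ is absolutely irreducible and $\mathcal{BF}\neq0$, then $X$ is torsion. If moreover $T/\varpi T$ is absolutely irreducible, then $\on{char}(X)$ divides $\on{char}(H^1_\LL(\QQ)/\Lambda\,\mathcal{BF})$.
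\end{coro}

When the characters of $f$ and $g$ are inverse to each other, for instance in level one, $G_{\QQ(\mu_{p^\infty})}$ acts on $V$ through $\on{SO}_4$. Every element of $\on{SO}_4$ has a fixed space of even dimension, so (H) fails for all $p$ in this case.

\end{document}
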